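\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{openproblem}{Open Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
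\DeclareMathOperator{\spn}{span}

\begin{document}
\title{A differentiable structure and a Crofton formula for $\BV$ functions on metric spaces\footnote{{\it Keywords\,}: bounded variation, metric measure space, Poincar\'e inequality, differentiable structure, normal vector, Crofton formula.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Cheeger's differentiable structure to functions of bounded variation, including their jump and Cantor parts. On a complete metric space with a doubling measure and a $(1,1)$-Poincar\'e inequality, we construct a linear derivative $u\mapsto Du$, with values in the $\R^N$-valued measures, and one Borel field of norms on $\R^N$, such that the variation measure of every $\BV$ function $u$ is exactly the norm of $Du$. It follows that sets of finite perimeter have a finite-dimensional normal vector, and that perimeter can be computed, up to constants, by counting intersections with curves.
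\end{abstract}

\section{Introduction}

Lipschitz functions on $\R^n$ are differentiable almost everywhere. Cheeger~\cite{C} showed that this remains true on a metric space with a doubling measure $\mu$ and a Poincar\'e inequality. Such a space carries a measurable bundle of normed spaces of bounded dimension. Every Lipschitz or Sobolev function $u$ has a differential $du$ in this bundle, which depends linearly on $u$ and whose norm is the minimal weak upper gradient.

To our knowledge, there has been no such theorem for functions of bounded variation. In $\R^n$ the derivative $Du$ of a $\BV$ function is a vector measure. The metric theory of Miranda~\cite{M} and Ambrosio~\cite{A} starts instead from a scalar measure $\|Du\|$, defined by relaxation. Cheeger's bundle cannot supply the missing direction, since it is defined only $\mu$-almost everywhere, while jump parts, Cantor parts and perimeters live on $\mu$-null sets.

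The scalar theory is by now well developed. Lahti and Shanmugalingam~\cite{LS} proved that $\BV$ functions are quasicontinuous in a multi-valued sense, and Lahti~\cite{L} proved Federer's characterization of sets of finite perimeter. For differentiability at $\mu$-almost every point, see \cite{EGLS,LL}. As for directions, a $\BV$ function can be differentiated along vector fields with divergence \cite{DM,BCM,GM}, see also~\cite{MMS}, and countably many test plans recover $\|Du\|$, by~\cite{NPS}. Brena and Gigli~\cite{BG} regard $Du$ as a measure with values in the dual of an infinite-dimensional space of vector fields. Finite-dimensional descriptions are known when the space is defined by vector fields, as Carnot groups are, and in $\mathrm{RCD}(K,N)$ spaces, where they rest on second order calculus \cite{DGP,BPS,BG}. We show that doubling and the Poincar\'e inequality alone suffice.

Let $(X,d,\mu)$ be a complete metric space with a doubling measure that supports a $(1,1)$-Poincar\'e inequality; the definitions are collected in Section~\ref{sec:background}. We call a measurable section $b$ of Cheeger's tangent bundle an \emph{admissible field} if $|b|\le 1$ and $\dive b\in L^\infty(X)$. The derivative of $u\in\BV_{\loc}(X)$ along $b$ is the signed measure $D_bu$ given by
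\begin{equation}\label{eq:pairing}
\int_X\varphi\,dD_bu=-\int_X u\,\big(b(\varphi)+\varphi\dive b\big)\,d\mu,
\qquad \varphi\in\Lip_c(X).
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is $N\in\N$, depending only on the doubling and Poincar\'e constants, for which the following holds. There exist a countable Borel partition $\{A_k\}$ of $X$, compactly supported admissible fields $b_{k,1},\ldots,b_{k,N}$, and norms $\|\cdot\|_x$ on $\R^N$, Borel in $x\in X$, with
\[
|\xi|_\infty\le\|\xi\|_x\le 2|\xi|_1,
\]
such that for every $u\in\BV_{\loc}(X)$ the $\R^N$-valued measure
\[
Du:=\sum_k\chi_{A_k}\,\big(D_{b_{k,1}}u,\ldots,D_{b_{k,N}}u\big)
\]
satisfies
\begin{equation}\label{eq:main}
Du=\nu_u\,\|Du\|,\qquad \|\nu_u(x)\|_x=1\quad\text{for $\|Du\|$-a.e. }x\in X.
\end{equation}
Given a countable family $\mathcal F$ of admissible fields, these objects can be chosen so that for each $b\in\mathcal F$ there is a bounded Borel map $\beta_b\colon X\to\R^N$ with $D_bu=\beta_b\cdot Du$ for every $u\in\BV_{\loc}(X)$.
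\end{theorem}

The partition, the fields and the norms do not depend on $u$, and the norms are defined at every point. Thus $D$ is linear and local, and $\|Du\|$ is exactly the total variation of $Du$. For Lipschitz functions, $D$ is Cheeger's differential evaluated on the fields $b_{k,l}$. For a set $E$ of finite perimeter, $\nu_E:=\nu_{\chi_E}$ is a unit normal in the sense of De Giorgi. We will see that it gives a Gauss--Green formula and detects tangency of boundaries. We make no claim about rectifiability.

Theorem~\ref{thm:main} also provides a substitute for the lines parallel to the coordinate axes, on which much of the Euclidean theory is built. Such a substitute was sought in \cite{KLS} and \cite[Section~6]{LS}. The pencils of curves constructed in \cite{FO,DEKS} depend on a pair of points, and so on a scale. The curves in the next theorem are chosen once, and serve for all scales and all sets. Here $\partial^*E$ is the measure theoretic boundary and $\cH$ is the Hausdorff measure of codimension one.

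\begin{theorem}\label{thm:crofton}
There exist a countable Borel partition $\{A_k\}$ of $X$ and finite measures $\pi_k$ on the space of curves, with $\int\!\int_\gamma g\,ds\,d\pi_k(\gamma)\le N\int_Xg\,d\mu$ for all Borel functions $g\ge0$, such that the measure
\[
\cI(A):=\sum_k\int\#\gamma^{-1}(A\cap A_k)\,d\pi_k(\gamma)
\]
satisfies $\cI\le C\cH$ and
\[
\tfrac12\,P(E,A)\le\cI(A\cap\partial^*E)\le C\,P(E,A)
\]
for every set $E$ of finite perimeter and every Borel set $A$. The constants $N$ and $C$ depend only on the doubling and Poincar\'e constants.
\end{theorem}

We prove Theorem~\ref{thm:main} in two steps. In Proposition~\ref{prop:rank} we show that the derivatives of any $N+1$ functions are linearly dependent almost everywhere. This adapts the counting argument of Cheeger~\cite{C} and Keith~\cite{Kei} to singular measures. It does not yet give a bundle, because no $\sigma$-finite measure need dominate all the measures $\|Du\|$; on $\R$ they include every Dirac mass. In Proposition~\ref{prop:bundle} we obtain one Borel bundle for all functions at once. The problem resembles that of the tangent fields for curves studied by Alberti, Cs\"ornyei and Preiss~\cite{ACP} and by David, Eriksson-Bique and Schul~\cite{DES}. We solve it by sorting pieces of derivatives into countably many compact classes, and separating incompatible classes with a minimax argument modelled on Rainwater's lemma~\cite{R}.

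\section{Background}\label{sec:background}

Here we fix notation and list the known results that will be used.

We assume that $(X,d)$ is complete and that $\mu$ is a Borel measure with
\[
0<\mu(B(x,2r))\le C_d\,\mu(B(x,r))<\infty
\]
for all $x\in X$ and $r>0$. Balls $B(x,r)$ are open, and $\overline B(x,r):=\{y:d(x,y)\le r\}$ is compact. A set is \emph{$r$-separated} if its points have mutual distance at least $r$. With $Q:=\log_2C_d$ and $r\le R$, every $r$-separated subset $Y$ of a closed ball of radius $R$ satisfies
\begin{equation}\label{eq:packing}
\#Y\le C(R/r)^Q.
\end{equation}
We also assume the $(1,1)$-Poincar\'e inequality: there are $C_P>0$ and $\lambda\ge1$ such that
\[
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le \frac{C_P\,r}{\mu(\lambda B)}\int_{\lambda B}g\,d\mu
\]
for all balls $B=B(x,r)$, all $u\in L^1_{\loc}(X)$ and all upper gradients $g$ of $u$. Here $u_B$ is the mean of $u$ on $B$ and $\lambda B:=B(x,\lambda r)$. The constants $C,C_1,C_2,\ldots$ depend only on $C_d$, $C_P$ and $\lambda$.

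A \emph{Radon measure} is a Borel measure that is finite on bounded sets. We write $|\cdot|_1$ and $|\cdot|_\infty$ for the $\ell^1$ and $\ell^\infty$ norms. Curves are rectifiable, nonconstant, and parametrized by arc length on $[0,\ell_\gamma]$. We fix $o\in X$ and, for $R\in\N$, a compactly supported $1/R$-Lipschitz function $\eta_R\colon X\to[0,1]$ that equals $1$ on $B(o,R)$.

For a locally Lipschitz function $f$, let $\Lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$. The variation of $u\in L^1_{\loc}(X)$ in an open set $\Omega$ is
\[
\|Du\|(\Omega):=\inf\Big\{\liminf_{i\to\infty}\int_\Omega\Lip u_i\,d\mu:\ u_i\in\Lip_{\loc}(\Omega),\ u_i\to u\text{ in }L^1_{\loc}(\Omega)\Big\}.
\]
By \cite[Theorem~6.1]{C}, upper gradients give the same quantity, so this agrees with the definition in~\cite{LS}. We write $u\in\BV_{\loc}(X)$ if it is finite for all bounded $\Omega$, and $u\in\BV(X)$ if $\|u\|_{\BV}:=\|u\|_{L^1(X)}+\|Du\|(X)<\infty$. The variation is convex, homogeneous and lower semicontinuous in $L^1_{\loc}$. For $u\in\BV_{\loc}(X)$ it extends to a Radon measure, and $\eta_Ru\in\BV(X)$. Bounded subsets of $\BV(X)$ are relatively compact in $L^1_{\loc}(X)$. For these facts see \cite[Section~3]{M}. By approximation,
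\begin{equation}\label{eq:poincare}
\int_{B(x,r)}|u-u_{B(x,r)}|\,d\mu\le Cr\,\|Du\|(B(x,\lambda r)).
\end{equation}

A set $E$ has \emph{finite perimeter} if $P(E,\cdot):=\|D\chi_E\|$ is a finite measure. The coarea formula \cite[Proposition~4.2]{M} states that for Borel sets $A$,
\begin{equation}\label{eq:coarea}
\|Du\|(A)=\int_\R P(\{u>t\},A)\,dt.
\end{equation}
Let $I_E$ and $O_E$ be the sets of points where $E$ has density $1$ and $0$, and let $\partial^*E:=X\setminus(I_E\cup O_E)$. Let
\[
\cH(A):=\lim_{\delta\to0}\,\inf\Big\{\sum_i\frac{\mu(B(x_i,r_i))}{r_i}:\ A\subset\bigcup_iB(x_i,r_i),\ r_i\le\delta\Big\}.
\]
By \cite[Theorem~5.3]{A} and \cite[Theorem~4.6]{AMP}, every set of finite perimeter satisfies
\begin{equation}\label{eq:theta}
P(E,A)=\int_{A\cap\partial^*E}\theta_E\,d\cH,\qquad c_0\le\theta_E\le C_d,
\end{equation}
where $c_0=c_0(C_d,C_P,\lambda)>0$.

Finally, by~\cite{C} there are a measurable bundle $T^*X$ of finite-dimensional normed spaces, defined $\mu$-a.e., and a linear, local map $f\mapsto df$ from locally Lipschitz functions to its sections. This map satisfies the Leibniz rule and $|df|=\Lip f$ $\mu$-a.e. The dual of $L^1(T^*X)$ is the space $L^\infty(TX)$ of bounded sections of the dual bundle. For $b\in L^\infty(TX)$ we put $b(f):=\langle b,df\rangle$. We say that $\dive b\in L^\infty(X)$ if there is a bounded function, so denoted, with
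\[
\int_Xb(f)\,d\mu=-\int_Xf\dive b\,d\mu\qquad\text{for all }f\in\Lip_c(X),
\]
where $\Lip_c(X)$ is the space of compactly supported Lipschitz functions.

\section{Directional derivatives}

In this section we express $\|Du\|$ through countably many directional derivatives. The measure $D_bu$ is Anzellotti's pairing~\cite{Anz}, and both lemmas are variants of results in \cite{DM,BCM,GM,NPS}. We prove them in the form that we need.

\begin{lemma}\label{lem:pairing}
Let $b$ be admissible and $u\in\BV_{\loc}(X)$. Then \eqref{eq:pairing} defines a signed Radon measure with $|D_bu|\le\|Du\|$. If $u_n\to u$ in $L^1_{\loc}(X)$ and $\sup_n\|Du_n\|(X)<\infty$, then $D_bu_n\to D_bu$ weakly*.
\end{lemma}

\begin{proof}
Let $\Omega$ be open and bounded, and let $\varphi\in\Lip_c(X)$ have support in $\Omega$. If $u\in\Lip_{\loc}(\Omega)$, the definition of $\dive b$, applied to $\varphi u$, shows that the right-hand side of \eqref{eq:pairing} equals $\int\varphi\,b(u)\,d\mu$. Its absolute value is therefore at most $\|\varphi\|_\infty\int_\Omega\Lip u\,d\mu$. For general $u$, approximation gives the bound $\|\varphi\|_\infty\|Du\|(\Omega)$. The Riesz representation theorem now gives $D_bu$, with $|D_bu|\le\|Du\|$ on open sets and hence on Borel sets. The last claim follows from \eqref{eq:pairing} and the uniform bound on the masses.
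\end{proof}

If $b$ is admissible, then so is $\eta_Rb$, with divergence $b(\eta_R)+\eta_R\dive b$, and
\begin{equation}\label{eq:cutoff}
D_{\eta_Rb}u=\eta_R\,D_bu.
\end{equation}

\begin{lemma}\label{lem:norming}
There is a sequence $b_1,b_2,\ldots$ of compactly supported admissible fields such that for every $u\in\BV_{\loc}(X)$,
\begin{equation}\label{eq:norming}
\sup_{j\in\N}\left|\frac{dD_{b_j}u}{d\|Du\|}\right|=1\qquad\|Du\|\text{-a.e.}
\end{equation}
\end{lemma}

\begin{proof}
The functional $J(u):=\|Du\|(X)$ on $L^1(X)$ is convex, homogeneous and lower semicontinuous. Hence $J(u)=\sup_{h\in\mathcal K}\int hu\,d\mu$, where
\[
\mathcal K:=\Big\{h\in L^\infty(X):\ \int_Xhv\,d\mu\le J(v)\text{ for all }v\in L^1(X)\Big\}.
\]
Bounded subsets of $L^\infty(X)$ are weak* separable, so we may replace $\mathcal K$ in this formula by a countable subset $\{h_i\}$ that does not depend on $u$.

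For $f\in\Lip_c(X)$ we have $|\int h_if\,d\mu|\le\int|df|\,d\mu$. By the Hahn--Banach theorem, the functional $df\mapsto\int h_if\,d\mu$ is represented by some $a_i\in L^\infty(TX)$ with $|a_i|\le1$. Then $\dive a_i=-h_i$, so $a_i$ is admissible. Let $(b_j)$ enumerate the fields $\eta_Ra_i$. For $u\in\BV(X)$, by \eqref{eq:cutoff},
\[
D_{\eta_Ra_i}u(X)=\int_Xu\,\big(\eta_Rh_i-a_i(\eta_R)\big)\,d\mu\to\int_Xh_iu\,d\mu\qquad\text{as }R\to\infty.
\]
Thus $\sup_jD_{b_j}u(X)\ge\|Du\|(X)$. The left-hand side of \eqref{eq:norming} is at most $1$, and we have shown that its integral is at least $\|Du\|(X)$. This proves \eqref{eq:norming}. For $u\in\BV_{\loc}(X)$ we apply this to $\eta_Ru$, which agrees with $u$ on $B(o,R)$.
\end{proof}

We fix such a sequence for the rest of the paper. Adding fields does not affect \eqref{eq:norming}, so we may assume that it contains $\eta_Rb$ for all $R\in\N$ and all $b$ in the family $\mathcal F$ of Theorem~\ref{thm:main}. We abbreviate $D_j:=D_{b_j}$. Let $Z:=[-1,1]^\N$, with the product topology, and let
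\[
z_u=(z_u^j)_{j\in\N}\colon X\to Z,\qquad D_ju=z_u^j\,\|Du\|,
\]
be a Borel choice of densities. Then $|z_u|_\infty=1$ holds $\|Du\|$-a.e.

\section{Proof of Theorem~\ref{thm:main}: finitely many functions}

In this section we find the number $N$. We will work with measures that need not be doubling, and so we use the following standard substitute for the Lebesgue differentiation theorem; compare~\cite{H}.

\begin{lemma}\label{lem:lebesgue}
Let $\sigma$ and $\sigma'$ be mutually singular Radon measures, let $Y$ be a separable Banach space, and let $f\in L^1_{\loc}(\sigma;Y)$. Then for $\sigma$-a.e. $x\in X$,
\begin{equation}\label{eq:lebesgue}
\int_{B(x,r)}\|f-f(x)\|\,d\sigma+\sigma'(B(x,r))=o\big(\sigma(B(x,5r))\big)\qquad\text{as }r\to0,
\end{equation}
and there are arbitrarily small $r>0$ with
\begin{equation}\label{eq:good radius}
\sigma(B(x,20r))\le C_1\,\sigma(B(x,r)),\qquad C_1:=20^{Q+1}.
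\end{equation}
\end{lemma}

\begin{proof}
For a finite measure $\vartheta$ and $t>0$, the $5$-covering theorem shows that
\[
\{x:\ \vartheta(B(x,r))>t\,\sigma(B(x,5r))\text{ for some }r<1\}
\]
has outer $\sigma$-measure at most $\vartheta(X)/t$. Formula \eqref{eq:lebesgue} is clear when $f$ is continuous and $\sigma'$ is concentrated on a compact $\sigma$-null set. Locally, general $f$ and $\sigma'$ are limits of such objects in $L^1(\sigma;Y)$ and in total variation, so the weak type estimate gives \eqref{eq:lebesgue} in the usual way.

Next, let $A$ be a bounded set of points at which \eqref{eq:good radius} fails for all $r\le r_0$. Then $\sigma(B(x,20^{-n}r_0))\le MC_1^{-n}$ for all $x\in A$ and $n\in\N$, with $M$ independent of $x$ and $n$. By \eqref{eq:packing}, $A$ is covered by $O(20^{nQ})$ of these balls, so $\sigma(A)=0$. The exceptional set is a countable union of such sets $A$.
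\end{proof}

\begin{proposition}\label{prop:rank}
There is $N=N(C_d,C_P,\lambda)$ with the following property. Let $\sigma$ be a Radon measure, and let $u_0,\ldots,u_N\in\BV_{\loc}(X)$ satisfy $\|Du_i\|\le\sigma$. Write $D_ju_i=w_i^j\sigma$ with Borel maps $w_i=(w_i^j)_j\colon X\to Z$. Then $w_0(x),\ldots,w_N(x)$ are linearly dependent for $\sigma$-a.e. $x\in X$.
\end{proposition}

\begin{proof}
Let $0<\delta\le1/\lambda$, $x\in X$ and $r>0$. Take a maximal $\delta r$-separated subset $\{y_l\}$ of $B(x,2r)$. The balls $B_l:=B(y_l,\delta r)$ cover $B(x,2r)$. The balls $\lambda B_l$ lie in $B(x,3r)$, and by \eqref{eq:packing} their overlap is bounded independently of $\delta$. Summing \eqref{eq:poincare}, we find that every $u\in\BV_{\loc}(X)$ with $u_{B_l}=0$ for all $l$ satisfies
\begin{equation}\label{eq:small}
\int_{B(x,2r)}|u|\,d\mu\le C_2\,\delta r\,\|Du\|(B(x,3r)),
\end{equation}
where $C_2$ does not depend on $\delta$. Fix $\delta:=\min\{1/\lambda,\,1/(12C_1C_2)\}$, and let $N$ be the bound for the number of balls $B_l$ given by \eqref{eq:packing}.

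Let $S:=\{a\in\R^{N+1}:|a|_1=1\}$. For $a\in S$ put
\[
u_a:=\sum_ia_iu_i,\qquad q_x(a):=\Big|\sum_ia_iw_i(x)\Big|_\infty.
\]
Since $\|Du_a\|\le\sigma$, Lemma~\ref{lem:norming} shows that $\|Du_a\|$ has density $q_x(a)$ with respect to $\sigma$, for every $a\in S$. Moreover, $x\mapsto q_x$ is a bounded Borel map into the separable space $C(S)$. Fix $x\in\supp\sigma$ at which the conclusions of Lemma~\ref{lem:lebesgue} hold for this map and for every $w_i^j$, with $\sigma'=0$. This excludes only a $\sigma$-null set.

Suppose that the vectors $w_i(x)$ are independent. Then $\min_Sq_x>0$, and by compactness of $S$ there is $m\in\N$ such that
\begin{equation}\label{eq:finite}
\max_{j\le m}\Big|\sum_ia_iw_i^j(x)\Big|\ge\tfrac12\,q_x(a)\qquad\text{for all }a\in S.
\end{equation}
Let $r\to0$ through radii satisfying \eqref{eq:good radius}. For each such $r$, the conditions $(u_a)_{B_l}=0$ form at most $N$ homogeneous linear equations in $N+1$ unknowns, so they have a solution $a=a(r)\in S$. Choose $j=j(r)\le m$ attaining the maximum in \eqref{eq:finite}. Let $\varphi\colon X\to[0,1]$ be $2/r$-Lipschitz, equal to $1$ on $B(x,r)$, and supported in $\overline B(x,3r/2)$.

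The terms $o(1)$ below are uniform in $a\in S$ and $j\le m$. By \eqref{eq:lebesgue}, \eqref{eq:good radius} and \eqref{eq:finite},
\[
\Big|\int_X\varphi\,dD_ju_a\Big|\ge\big(\tfrac12\,q_x(a)-o(1)\big)\,\sigma(B(x,r)).
\]
On the other hand, $\max_{j\le m}\|\dive b_j\|_\infty\le1/r$ for small $r$. Hence \eqref{eq:pairing} and \eqref{eq:small}, followed by \eqref{eq:lebesgue} and \eqref{eq:good radius}, give
\begin{align*}
\Big|\int_X\varphi\,dD_ju_a\Big|
&\le\frac3r\int_{B(x,2r)}|u_a|\,d\mu
\le3C_2\delta\int_{B(x,3r)}q_y(a)\,d\sigma(y)\\
&\le\big(3C_1C_2\delta\,q_x(a)+o(1)\big)\,\sigma(B(x,r)).
\end{align*}
Since $3C_1C_2\delta\le1/4$, it follows that $q_x(a(r))\to0$. This contradicts $\min_Sq_x>0$.
\end{proof}

Unlike the rank of Cheeger's bundle, $N$ is not controlled by the Hausdorff dimension.

\begin{example}
Let $X$ consist of $n\ge2$ half-lines joined at a point $0$, with the length metric and the length measure. The case $n=4$ is essentially \cite[Example~5.1]{LS}. If $u$ has the constant value $a_i$ on the $i$th half-line, then
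\[
\|Du\|(\{0\})=\min_{c\in\R}\sum_{i=1}^n|a_i-c|.
\]
By \eqref{eq:main}, this is the norm of the vector $Du(\{0\})\in\R^N$, which depends linearly on $a$. It vanishes only for constant $a$, so $N\ge n-1$, although Cheeger's bundle has rank one.
\end{example}

\begin{example}
The Poincar\'e inequality cannot be dropped. Let $X\subset\R^2$ be the closure of the union of the segments $L_i:=\{(t,2^{-i}t):0\le t\le1\}$, $i\in\N$, and let $\mu$ be $2^{-i}$ times length on $L_i$. For $x=(t,2^{-i}t)$ with $t>0$, and for $r\le1$, the measure $\mu(B(x,r))$ is comparable to $r\min\{1,\max\{2^{-i},r/t\}\}$. So $\mu$ is doubling. For a nonzero finitely supported sequence $(a_i)$, the function $u=\sum_ia_i\chi_{L_i}$ is in $\BV(X)$, and
\[
\|Du\|(\{0\})\ge\min_{c\in\R}\sum_i2^{-i}|a_i-c|>0.
\]
Hence $\|Du\|(\{0\})$ is not the norm of any linear map of $u$ into a finite-dimensional space.
\end{example}

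\section{Proof of Theorem~\ref{thm:main}: all functions at once}

We now construct one bundle of rank at most $N$ that contains $z_u$ for every $u$. Let $\cB:=\{u:\|u\|_{\BV}\le1\}$, with the topology of $L^1_{\loc}(X)$. Let $\cM$ be the set of positive measures on $X$ of mass at most $1$, with the weak* topology. Both sets are convex, compact and metrizable. We write $D^{(m)}u:=(D_1u,\ldots,D_mu)$.

The first lemma extends Proposition~\ref{prop:rank} from finite families to measurable ones. A similar averaging is used for currents in~\cite{AM}.

\begin{lemma}\label{lem:average}
Let $m\in\N$ and let $\PP$ be a Borel probability measure on $\cB$. Then there are subspaces $W(x)\subset\R^m$, $x\in X$, of dimension at most $N$, such that the orthogonal projection $\Pi(x)$ onto $W(x)^\perp$ is Borel in $x$, and the measure $\Pi\,D^{(m)}u$ vanishes for $\PP$-a.e. $u$.
\end{lemma}

\begin{proof}
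Let $\{T_k\}_{k\in\N}$ be a countable algebra that generates the Borel sets of $\cB$. Let $u_k:=\int_{T_k}u\,d\PP(u)$, the integral being taken in $L^1$ of each ball. By convexity and lower semicontinuity, $u_k\in\cB$. For every bounded Borel map $\psi\colon X\to\R^m$, the function $u\mapsto\int\psi\cdot dD^{(m)}u$ is bounded and Borel on $\cB$, and
\begin{equation}\label{eq:fubini}
\int_X\psi\cdot dD^{(m)}u_k=\int_{T_k}\int_X\psi\cdot dD^{(m)}u\;d\PP(u).
\end{equation}
Indeed, this follows from \eqref{eq:pairing} when $\psi$ is Lipschitz with compact support, and then in general from the monotone class theorem.

Let $\sigma:=\sum_k2^{-k}\|Du_k\|$, write $D^{(m)}u_k=w_k\sigma$ with $w_k$ Borel, and let $W(x):=\spn\{w_k(x):k\in\N\}$. By Proposition~\ref{prop:rank}, applied to each $(N+1)$-tuple of the functions $2^{-k}u_k$, we have $\dim W(x)\le N$ outside a $\sigma$-null Borel set. On that set we redefine $W(x):=\{0\}$. The Gram--Schmidt process shows that $\Pi$ is Borel, and $\Pi\,D^{(m)}u_k=0$ for all $k$.

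Apply \eqref{eq:fubini} to $\Pi\psi$. The function $u\mapsto\int\Pi\psi\cdot dD^{(m)}u$ has integral zero over every $T_k$, so it vanishes $\PP$-a.e. The lemma follows by letting $\psi$ run through a countable dense subset of $C_0(X;\R^m)$.
\end{proof}

Next we define compact classes of measures on which a derivative has almost constant direction. A \emph{label} is a quadruple $\tau=(m,v,\eps,\rho)$ with $m\in\N$, $v\in\Q^m$ and positive $\eps,\rho\in\Q$. There are countably many labels. For $u\in\cB$ and $\alpha\in\cM$, let $K_\tau(u,\alpha)$ be the set of points $x\in\overline B(o,1/\rho)$ such that
\begin{equation}\label{eq:class}
|D_ju-v_j\alpha|(B(x,r))\le\eps\,\alpha(\overline B(x,5r))\qquad\text{for all }j\le m\text{ and }0<r<\rho.
\end{equation}
Define
\[
\cT_\tau:=\big\{(u,\alpha,\omega)\in\cB\times\cM\times\cM:\ \omega\le\alpha,\ \supp\omega\subset K_\tau(u,\alpha)\big\}.
\]
This set contains $(0,0,0)$.

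\begin{lemma}\label{lem:compact}
The sets $K_\tau(u,\alpha)$ and $\cT_\tau$ are compact. There is a constant $C_3$ such that $|D_ju-v_j\alpha|\le C_3\eps\,\alpha$ as measures on $K_\tau(u,\alpha)$, for all $j\le m$.
\end{lemma}

\begin{proof}
Suppose that $(u_n,\alpha_n,x_n)\to(u,\alpha,x)$ and $x_n\in K_\tau(u_n,\alpha_n)$. Let $0<s<r<\rho$. For large $n$ we have $B(x,r-s)\subset B(x_n,r)$ and $\overline B(x_n,5r)\subset\overline B(x,5r+s)$. By Lemma~\ref{lem:pairing}, $D_ju_n-v_j\alpha_n\to D_ju-v_j\alpha$ weakly*. Using semicontinuity on open and on compact sets, we obtain
\[
|D_ju-v_j\alpha|(B(x,r-s))\le\eps\limsup_{n\to\infty}\alpha_n(\overline B(x_n,5r))\le\eps\,\alpha(\overline B(x,5r+s)).
\]
Letting $s\to0$ gives $x\in K_\tau(u,\alpha)$. In particular, $K_\tau(u,\alpha)$ is compact. If $\omega_n\to\omega$, then every point of $\supp\omega$ is a limit of points $x_n\in\supp\omega_n$. The inequality $\omega\le\alpha$ also passes to limits, so $\cT_\tau$ is closed, and hence compact.

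Let $K\subset K_\tau(u,\alpha)$ be compact and let $r<\rho$. Sum \eqref{eq:class} over a maximal $r$-separated subset of $K$. By \eqref{eq:packing}, the enlarged balls have bounded overlap, so
\[
|D_ju-v_j\alpha|(K)\le C_3\eps\,\alpha(\{x:\dist(x,K)\le5r\}).
\]
The right-hand side tends to $C_3\eps\,\alpha(K)$ as $r\to0$, and inner regularity finishes the proof.
\end{proof}

We call labels $\tau_i=(m,v^i,\eps,\rho_i)$, $i=0,\ldots,N$, \emph{incompatible} if any vectors $\zeta^0,\ldots,\zeta^N\in\R^m$ with $|\zeta^i-v^i|_\infty\le C_3\eps$ are linearly independent. The next lemma is the key step. It allows us to discard one of the corresponding classes at every point.

\begin{lemma}\label{lem:separate}
If $\tau_0,\ldots,\tau_N$ are incompatible, then there are Borel sets $H_0,\ldots,H_N$ that cover $X$ and satisfy $\omega(H_i)=0$ for every $i$ and every $(u,\alpha,\omega)\in\cT_{\tau_i}$.
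\end{lemma}

\begin{proof}
Let $\mathcal P$ be the compact convex set of tuples $p=(\PP_0,\ldots,\PP_N)$, where $\PP_i$ is a Borel probability measure on $\cT_{\tau_i}$. Let $\Phi$ be the convex set of tuples $f=(f_0,\ldots,f_N)$ of nonnegative continuous functions on $X$ with $\sum_if_i=1$, equipped with the uniform norm. Put
\[
\overline\omega_i:=\int\omega\,d\PP_i(u,\alpha,\omega),\qquad
\Lambda(p,f):=\sum_{i=0}^N\int_Xf_i\,d\overline\omega_i.
\]

\paragraph{Step 1.} We show that $\inf_{f\in\Phi}\Lambda(p,f)=0$ for each $p\in\mathcal P$. Let $\PP$ be the average of the marginals of $\PP_0,\ldots,\PP_N$ on $\cB$, and let $W$ be given by Lemma~\ref{lem:average}. The Borel sets
\[
G_i:=\{x\in X:\ |\zeta-v^i|_\infty\le C_3\eps\text{ for some }\zeta\in W(x)\}
\]
have empty intersection, because the labels are incompatible and $\dim W(x)\le N$.

For $\PP_i$-a.e. $(u,\alpha,\omega)$ we have $\Pi\,D^{(m)}u=0$. By Lemma~\ref{lem:compact}, on $K_{\tau_i}(u,\alpha)$ we can write $D^{(m)}u=\zeta\alpha$ with $|\zeta-v^i|_\infty\le C_3\eps$. Thus $\zeta(x)\in W(x)$, and so $x\in G_i$, for $\alpha$-a.e. $x\in K_{\tau_i}(u,\alpha)$. Consequently $\omega(X\setminus G_i)=0$, and integration gives $\overline\omega_i(X\setminus G_i)=0$.

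The sets $X\setminus G_i$ cover $X$. Given $\kappa>0$, we can therefore choose disjoint compact sets $L_i\subset X\setminus G_i$ whose union $L$ satisfies $\sum_i\overline\omega_i(X\setminus L)<\kappa$. Take $f\in\Phi$ with $f_i=1$ on $L_i$ for all $i$. Then $f_i=0$ on $L\setminus L_i$ and $\overline\omega_i(L_i)=0$, so $\Lambda(p,f)<\kappa$.

\paragraph{Step 2.} All the measures $\omega$ involved are supported in one compact ball. So $\Lambda$ is affine and continuous in each variable. Since $\mathcal P$ is compact, the minimax theorem \cite[Corollary~3.3]{S} gives
\[
\inf_{f\in\Phi}\,\sup_{p\in\mathcal P}\Lambda(p,f)=\sup_{p\in\mathcal P}\,\inf_{f\in\Phi}\Lambda(p,f)=0.
\]
Testing with Dirac masses, we find for each $n\in\N$ some $f^n\in\Phi$ such that
\[
\int_Xf_i^n\,d\omega\le2^{-n}\qquad\text{for all $i$ and all }(u,\alpha,\omega)\in\cT_{\tau_i}.
\]
Let $H_i:=\{x:\sum_nf_i^n(x)=\infty\}$. Then $\omega(H_i)=0$ for all these $\omega$. The sets $H_i$ cover $X$, because $\sum_if_i^n=1$ for every $n$.
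\end{proof}

\begin{proposition}\label{prop:bundle}
There are Borel maps $s_1,s_2,\ldots\colon X\to Z$ such that the space $V(x):=\spn\{s_i(x):i\in\N\}$ has dimension at most $N$ for every $x\in X$, and for every $u\in\BV_{\loc}(X)$ we have $z_u(x)\in V(x)$ for $\|Du\|$-a.e. $x$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:separate} to each of the countably many incompatible tuples. For a label $\tau$, let $H_\tau$ be the union of all the resulting sets $H_i$ for which $\tau_i=\tau$. Then
\begin{itemize}
\item[(a)] $\omega(H_\tau)=0$ whenever $(u,\alpha,\omega)\in\cT_\tau$;
\item[(b)] $H_{\tau_0}\cup\ldots\cup H_{\tau_N}=X$ whenever $\tau_0,\ldots,\tau_N$ are incompatible.
\end{itemize}
For $m\in\N$, $v\in\Q^m$ and rational $\eps>0$, define an open subset of $Z$ and a Borel subset of $X$ by
\[
U_{m,v,\eps}:=\{z\in Z:\ |z_j-v_j|<\eps\text{ for all }j\le m\},\qquad
F_{m,v,\eps}:=\bigcap_\rho H_{(m,v,\eps,\rho)}.
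\]
For $x\in X$, consider the compact set
\[
\cN(x):=Z\setminus\bigcup\{U_{m,v,\eps}:\ x\in F_{m,v,\eps}\}.
\]

\paragraph{Step 1.} We show that $z_u(x)\in\cN(x)$ for $\|Du\|$-a.e. $x$. Replacing $u$ by a positive multiple of $\eta_Ru$, we may assume that $u\in\cB$. Let $\alpha:=\|Du\|$. It suffices to prove, for fixed $m,v,\eps$, that
\begin{equation}\label{eq:null}
\alpha\big(\{x\in F_{m,v,\eps}:\ z_u(x)\in U_{m,v,\eps}\}\big)=0.
\end{equation}
By \eqref{eq:lebesgue}, for $\alpha$-a.e. $x$ and all $j\le m$,
\[
|D_ju-v_j\alpha|(B(x,r))\le\big(|z_u^j(x)-v_j|+o(1)\big)\,\alpha(B(x,5r)).
\]
Hence $\alpha$-a.e. point with $z_u(x)\in U_{m,v,\eps}$ lies in $K_\tau(u,\alpha)$ for some label of the form $\tau=(m,v,\eps,\rho)$. Let $\omega$ be the restriction of $\alpha$ to the compact set $K_\tau(u,\alpha)$. Then $(u,\alpha,\omega)\in\cT_\tau$, and (a) gives $\omega(F_{m,v,\eps})\le\omega(H_\tau)=0$. Taking the union over $\rho$ proves \eqref{eq:null}.

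\paragraph{Step 2.} We show that $\dim\spn\cN(x)\le N$ for every $x$. Otherwise there are independent vectors $z^0,\ldots,z^N\in\cN(x)$. For some $m$, their truncations to the first $m$ coordinates are independent. Independence is an open condition, so for a small rational $\eps>0$ it survives perturbations of size $(C_3+1)\eps$ in each coordinate. Choose $v^i\in\Q^m$ with $z^i\in U_{m,v^i,\eps}$. Since $z^i\in\cN(x)$, we have $x\notin F_{m,v^i,\eps}$. Thus $x\notin H_{\tau_i}$ for some label $\tau_i=(m,v^i,\eps,\rho_i)$. These labels are incompatible, which contradicts (b).

\paragraph{Step 3.} A compact set $L\subset Z$ is disjoint from $\cN(x)$ if and only if it is covered by finitely many sets $U_{m,v,\eps}$ with $x\in F_{m,v,\eps}$. This is a Borel condition on $x$. Open subsets of $Z$ are $\sigma$-compact, so $\{x:\cN(x)\cap O\ne\emptyset\}$ is Borel for every open $O\subset Z$. By the Kuratowski--Ryll-Nardzewski theorem \cite[Theorem~12.13]{Kec}, there are Borel maps $s_i$ such that $\{s_i(x)\}_i$ is a dense subset of $\cN(x)\cup\{0\}$ for every $x$. Finite-dimensional subspaces of $\R^\N$ are closed, so $V(x)=\spn\cN(x)$. Steps 1 and 2 now give the result.
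\end{proof}

It remains to choose well-conditioned coordinates on $V(x)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Partition $X$ into countably many Borel sets, on each of which fixed maps $s_{i_1},\ldots,s_{i_n}$, $0\le n\le N$, form a basis of $V(x)$. Consider one such set with $n\ge1$. Let $M_j(x)\in[-1,1]^n$ consist of the $j$th coordinates of the basis vectors. The number
\[
\Delta(x):=\sup_{j_1,\ldots,j_n}|\det(M_{j_1}(x),\ldots,M_{j_n}(x))|
\]
is positive and finite. Partition the set further, so that on each piece a fixed tuple $j_1,\ldots,j_n$ gives a determinant of absolute value greater than $\Delta(x)/2$. These pieces, together with the set where $n=0$, are the sets $A_k$.

By Cramer's rule, on $A_k$ we have $M_j=\sum_{l=1}^n\beta_{jl}M_{j_l}$ with Borel coefficients $|\beta_{jl}|\le2$. This means that
\begin{equation}\label{eq:cramer}
z_j=\sum_{l=1}^n\beta_{jl}(x)\,z_{j_l}\qquad\text{for all }x\in A_k,\ z\in V(x),\ j\in\N,
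\end{equation}
which is also true when $n=0$. Set $b_{k,l}:=b_{j_l}$ for $l\le n$. For $n<l\le N$, set $b_{k,l}:=0$ and $\beta_{jl}:=0$. With $\beta_j:=(\beta_{j1},\ldots,\beta_{jN})$, define
\[
\|\xi\|_x:=\max\Big\{|\xi|_\infty,\ \sup_{j\in\N}|\beta_j(x)\cdot\xi|\Big\}.
\]
These norms are Borel in $x$ and satisfy $|\xi|_\infty\le\|\xi\|_x\le2|\xi|_1$.

Let $u\in\BV_{\loc}(X)$. Then $Du=\nu_u\|Du\|$, where $\nu_u=(z_u^{j_1},\ldots,z_u^{j_n},0,\ldots,0)$ on $A_k$. By Proposition~\ref{prop:bundle} and \eqref{eq:cramer}, we have $\beta_j\cdot\nu_u=z_u^j$ for all $j$, $\|Du\|$-a.e. Hence $\|\nu_u(x)\|_x=|z_u(x)|_\infty=1$ for $\|Du\|$-a.e. $x$, which is \eqref{eq:main}.

The same identity gives $D_ju=\beta_j\cdot Du$. If $b\in\mathcal F$, then each $\eta_Rb$ is one of the fields $b_j$, and by \eqref{eq:cutoff} we have $D_bu=\beta_j\cdot Du$ on $B(o,R)$. We define $\beta_b$ to be this $\beta_j$ on $B(o,R)\setminus B(o,R-1)$.
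\end{proof}

Theorem~\ref{thm:main} gives a differentiation theorem in the style of Cheeger, with respect to an arbitrary measure.

\begin{corollary}
Let $\sigma$ be a Radon measure on $X$. There are countably many Borel sets $U_i$ covering $X$, and maps $\phi_i\in\BV(X)^N$, with the following property. For every $u\in\BV(X)$ and $\sigma$-a.e. $x\in U_i$ there is $a\in\R^N$ such that
\[
\lim_{r\to0}\frac{\|D(u-a\cdot\phi_i)\|(B(x,r))}{\sigma(B(x,5r))}=0.
\]
\end{corollary}

\begin{proof}
Write $Du=w_u\sigma+D^\perp u$, with $D^\perp u$ singular to $\sigma$. Since $L^1(\sigma;\R^N)$ is separable, there are $u_k\in\BV(X)$ such that the maps $w_{u_k}$ are dense among all the maps $w_u$. Then for each $u$ we have $w_u(x)\in W(x):=\spn\{w_{u_k}(x):k\in\N\}$ for $\sigma$-a.e. $x$. Let $\phi_i=(\phi_i^1,\ldots,\phi_i^N)$ run through the $N$-tuples of the functions $u_k$, and let $U_i$ be the set where the vectors $w_{\phi_i^l}(x)$ span $W(x)$. For $\sigma$-a.e. $x\in U_i$, choose $a$ with $w_u(x)=\sum_la_lw_{\phi_i^l}(x)$. By \eqref{eq:main}, $\|D(u-a\cdot\phi_i)\|$ is at most twice the sum of the variations of the components of $D(u-a\cdot\phi_i)$. The claim follows from \eqref{eq:lebesgue}, applied to the densities and the singular parts of $Du$ and $D\phi_i^l$.
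\end{proof}

For $\sigma=\mu$, this and \eqref{eq:poincare} say that $u-a\cdot\phi_i$ has mean oscillation $o(r)$ on $B(x,r)$. The corollary applies equally when $\sigma$ is a perimeter measure or a Cantor part.

\section{Application to sets of finite perimeter}

In this section we study the normal vector and then prove Theorem~\ref{thm:crofton}.

Let $E$ have finite perimeter. By \eqref{eq:theta} and Theorem~\ref{thm:main}, the unit vector $\nu_E(x)$ is defined for $\cH$-a.e. $x\in\partial^*E$. The perimeter measure is asymptotically doubling at almost every point \cite[Section~5]{A}. So \eqref{eq:lebesgue} gives the formula by which De Giorgi defined the reduced boundary,
\[
\nu_E(x)=\lim_{r\to0}\frac{D\chi_E(B(x,r))}{P(E,B(x,r))}\qquad\text{for $\cH$-a.e. }x\in\partial^*E.
\]
For $b\in\mathcal F$ and $\varphi\in\Lip_c(X)$ we also obtain the Gauss--Green formula
\[
\int_E\dive(\varphi b)\,d\mu=-\int_{\partial^*E}\varphi\;\beta_b\cdot\nu_E\;\theta_E\,d\cH,
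\]
in which $\beta_b$ does not depend on $E$. As in $\R^n$, two boundaries have the same normal precisely where the sets are tangent.

\begin{proposition}
Let $E$ and $F$ have finite perimeter. For $\cH$-a.e. $x\in\partial^*E\cap\partial^*F$, we have $\nu_E(x)=\nu_F(x)$ if and only if the symmetric difference $E\triangle F$ has density zero at $x$.
\end{proposition}

\begin{proof}
Let $A$ be the set of points of $\partial^*E\cap\partial^*F$ where $E\triangle F$ has density zero. It is disjoint from $\partial^*(E\setminus F)$ and $\partial^*(F\setminus E)$. Since $\chi_E-\chi_F=\chi_{E\setminus F}-\chi_{F\setminus E}$, formula \eqref{eq:theta} gives $D\chi_E=D\chi_F$ on $A$. Thus $\theta_E\nu_E=\theta_F\nu_F$, and so $\nu_E=\nu_F$, $\cH$-a.e. on $A$.

Conversely, let $A'$ be the set of points of $\partial^*E\cap\partial^*F$ where $\nu_E=\nu_F$ and $E\setminus F$ has positive upper density. For rational $q>0$, let $u:=\chi_E-q\chi_F$. By linearity and \eqref{eq:main}, we have $\|Du\|=|\theta_E-q\theta_F|\,\cH$ on $A'$. Now $u=1$ on $E\setminus F$ and $u\le0$ on $X\setminus E$, so $A'\subset\partial^*\{u>t\}$ for all $0<t<1$. By \eqref{eq:coarea} and \eqref{eq:theta}, $\|Du\|\ge c_0\cH$ on $A'$. Hence at $\cH$-a.e. point of $A'$ we have $|\theta_E-q\theta_F|\ge c_0$ for every rational $q>0$. No point has this property, so $\cH(A')=0$. Exchanging $E$ and $F$ finishes the proof.
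\end{proof}

We turn to curves. For a finite Borel measure $\pi$ on the space of curves and a Borel set $A\subset X$, let
\[
\cI_\pi(A):=\int\#\gamma^{-1}(A)\,d\pi(\gamma).
\]
The superlevel sets of the integrand are analytic, so it is $\pi$-measurable, and $\cI_\pi$ is a Borel measure.

\begin{lemma}\label{lem:upper}
Suppose that
\begin{equation}\label{eq:barycenter}
\int\!\int_\gamma g\,ds\,d\pi(\gamma)\le\int_Xg\,d\mu\qquad\text{for all Borel functions }g\ge0.
\end{equation}
Then $\cI_\pi\le C_d\cH$.
\end{lemma}

\begin{proof}
Let $\cH(A)<\infty$. For $n\in\N$, cover $A$ by balls $B_i$ of radii $r_i\le1/n$ with $\sum_i\mu(B_i)/r_i\le\cH(A)+1/n$, and put $g_n:=\sum_i\chi_{2B_i}/r_i$. Let $t_1,\ldots,t_p$ be distinct points of $\gamma^{-1}(A)$. If $\gamma(t_l)\in B_i$ and $n$ is large, then $[0,\ell_\gamma]$ contains an interval of length $r_i$ with endpoint $t_l$, and $\gamma$ maps it into $2B_i$. For large $n$ these $p$ intervals are disjoint. Hence $\#\gamma^{-1}(A)\le\liminf_n\int_\gamma g_n\,ds$. Since $\int g_n\,d\mu\le C_d(\cH(A)+1/n)$, Fatou's lemma gives the claim.
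\end{proof}

The lower bound uses two known results. The first is the decomposition theorem of Paolini and Stepanov; see \cite[Proposition~3.8 and Theorem~5.1]{PS1} and \cite[Theorem~3.1]{PS2}. If $T$ is a normal one-dimensional current on $X$ in the sense of~\cite{AK}, with mass measure $\|T\|$, then there is a finite measure $\pi$ on curves such that
\begin{equation}\label{eq:PS}
T(\varphi,f)=\int\!\int_0^{\ell_\gamma}\varphi(\gamma)\,(f\circ\gamma)'\,dt\,d\pi,
\qquad
\int_Xg\,d\|T\|=\int\!\int_\gamma g\,ds\,d\pi.
\end{equation}
Here $\varphi$ is bounded and Lipschitz, $f$ is Lipschitz, and $g\ge0$ is Borel. Moreover, the image of $\pi$ under either endpoint map is at most $\|T\|+\|\partial T\|$.

The second is \cite[Corollary~6.4]{LS}. If $E$ has finite perimeter, then the curves that have a subcurve joining $I_E$ to $O_E$ and avoiding $\partial^*E$ form a family of $1$-modulus zero. In other words, some Borel function $0\le g\in L^1(X)$ has infinite integral over all of them. Such a family is $\pi$-null whenever \eqref{eq:barycenter} holds.

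\begin{lemma}\label{lem:lower}
For every compactly supported admissible field $b$ there is a finite measure $\pi$ satisfying \eqref{eq:barycenter} such that
\[
|D_b\chi_E|(A)\le\cI_\pi(A\cap\partial^*E)
\]
for all sets $E$ of finite perimeter and all Borel sets $A$.
\end{lemma}

\begin{proof}
The formula $T(\varphi,f):=\int\varphi\,b(f)\,d\mu$ defines a normal current with compact support, with $\|T\|\le\mu$ and $\|\partial T\|=|\dive b|\,\mu$. Indeed, locality and the mass bound follow from $|b(f)|\le\Lip f$, and continuity in $f$ follows from $T(\varphi,f)=-\int f(b(\varphi)+\varphi\dive b)\,d\mu$. Let $\pi$ be as in \eqref{eq:PS}. Then \eqref{eq:barycenter} holds, and the distributions of the endpoints have bounded densities with respect to $\mu$.

Fix $\varphi\in\Lip_c(X)$. For Lipschitz $u$, integration by parts along each curve gives
\begin{equation}\label{eq:slicing}
\begin{split}
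&-\int_Xu\,\big(b(\varphi)+\varphi\dive b\big)\,d\mu\\
&\qquad=\int\Big(\big[(u\varphi)\circ\gamma\big]_0^{\ell_\gamma}-\int_0^{\ell_\gamma}u(\gamma)\,(\varphi\circ\gamma)'\,dt\Big)\,d\pi(\gamma).
\end{split}
\end{equation}
By the density bounds, both sides are continuous under convergence of $u$ in $L^1_{\loc}(X)$. So \eqref{eq:slicing} holds for $u:=\chi_{I_E}$, which equals $\chi_E$ $\mu$-a.e.

By \eqref{eq:theta} and Lemma~\ref{lem:upper}, $\cI_\pi(\partial^*E)<\infty$. Also $\mu(\partial^*E)=0$. Thus for $\pi$-a.e. $\gamma$, the set $\gamma^{-1}(\partial^*E)$ is finite and contains neither endpoint. By the result quoted from~\cite{LS}, for $\pi$-a.e. $\gamma$ the function $u\circ\gamma$ is constant on each complementary interval. For such a curve, the integrand on the right of \eqref{eq:slicing} equals
\[
\sum_{t\in\gamma^{-1}(\partial^*E)}\varphi(\gamma(t))\,\big((u\circ\gamma)(t+)-(u\circ\gamma)(t-)\big).
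\]
Therefore $|\int\varphi\,dD_b\chi_E|\le\int_{\partial^*E}|\varphi|\,d\cI_\pi$ for all $\varphi\in\Lip_c(X)$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crofton}]
Take $A_k$ and $b_{k,l}$ from Theorem~\ref{thm:main}. Let $\pi_{k,l}$ be the measure given by Lemma~\ref{lem:lower} for $b_{k,l}$, and let $\pi_k:=\sum_{l=1}^N\pi_{k,l}$. The sets $A_k$ are disjoint, so Lemma~\ref{lem:upper} gives $\cI\le NC_d\cH$. Together with \eqref{eq:theta}, this proves the upper bound. Since $1=\|\nu_E(x)\|_x\le2|\nu_E(x)|_1$ almost everywhere with respect to perimeter, Lemma~\ref{lem:lower} gives
\[
P(E,A)\le2\sum_k\sum_{l=1}^N|D_{b_{k,l}}\chi_E|(A\cap A_k)\le2\,\cI(A\cap\partial^*E).\qedhere
\]
\end{proof}

Like the charts in Cheeger's theorem, the sets $A_k$ have no topological regularity. In $\R^n$ the partition is unnecessary, and our method does not decide whether it can be removed in general.

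\begin{openproblem}
Is there a single $\sigma$-finite measure $\pi$ on curves that satisfies \eqref{eq:barycenter} and $P(E,X)\le C\,\cI_\pi(\partial^*E)$ for every set $E$ of finite perimeter? Can the countable family $\mathcal F$ in Theorem~\ref{thm:main} be replaced by the family of all admissible fields?
\end{openproblem}

\end{document}
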